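\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ga}{\mathsf{a}}
\newcommand{\gu}{\mathsf{u}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\heading}[1]{\stepcounter{section}\begin{center}{\bf \S\,\thesection. #1}\end{center}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{center}
{\bf\large In every dimension, explicit Epstein zeta-functions have a positive proportion of their zeros on the critical line.}
\end{center}
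\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\small Let $n\ge3$, and consider a positive definite quadratic form in $n$ variables whose parameters are algebraic numbers satisfying no relation of low degree. We prove that its Epstein zeta-function has mean square of order $T\log T$ on the critical line. For self-dual forms of this kind, a positive proportion of the zeros lie on the critical line, and a positive proportion lie off it.}
\end{center}

\heading{Introduction.}

A.~Selberg \cite{Sel} showed that a positive proportion of the zeros of $\zeta(s)$ lie on the critical line. The proportion is now known to exceed $2/3$ \cite{AF}. Selberg later obtained a positive proportion for linear combinations of Dirichlet $L$-functions; see \cite{Lam} for the history and for a recent improvement. I.~S.~Rezvyakova \cite{Rez} did the same for the Epstein zeta-function of an integral binary form. For such functions almost all zeros are expected to be on the line, and E.~Bombieri and D.~Hejhal \cite{BH} proved this conditionally. All these arguments write the function as a finite sum of Euler products.

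The Epstein zeta-function $\zeta_Q(s)$ of a form $Q$ in $n\ge3$ variables has the same gamma factor as in the binary case. Its critical line is $\Real s=n/4$. Here the positive proportion theorem can fail. For the sum of four squares
$$
\zeta_Q(s)=8(1-4^{1-s})\zeta(s)\zeta(s-1),
$$
and only $O(T)$ zeros up to height $T$ lie on the line $\Real s=1$. The same example shows that the exponent in the general estimate
\begin{equation}\label{known}
\int_T^{2T}|\zeta_Q(n/4+it)|^2dt\ll T^{n/2+\varepsilon}
\end{equation}
cannot always be lowered. This estimate is due to V.~Blomer \cite{Blo} for $n\ge4$, and to D.~Kelmer, A.~Kontorovich and C.~Lutsko \cite{KKL} for $n=3$. For a typical form one expects the order $T\log T$, and the detection of a positive proportion of zeros requires a bound of that precision. We have found in the literature no explicit form in three or more variables for which such a bound, or a positive proportion theorem, is proved.

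In this paper we prove both statements for explicit forms in every dimension $n\ge3$. We use no Euler product and no mollifier. We also show that for these forms ``a positive proportion'' cannot be replaced by ``almost all''. The conjecture on integral binary forms mentioned above, and the case of primitive Euler products of degree three raised in \cite{Rez}, remain open.

As in \cite{Rez}, the main difficulty is an additive problem. There are about $N^{n-1}$ pairs of integer vectors with $Q[v],Q[v']\le N$ and $|Q[v]-Q[v']|\le1$. We need the fluctuations in their distribution to be no larger than the diagonal contribution $N^{n/2}$. For $n=2$ the two orders coincide, and this case was studied by A.~Eskin, G.~Margulis and S.~Mozes \cite{EMM2}. For large $n$ the problem asks for almost square-root cancellation.

A theta series is bounded by a height function on the space of symplectic lattices (compare \cite{BGHM}), and moments of heights can be studied through the integral inequalities of \cite{EMM1}. In their usual form these inequalities reach only moments of order about $1/n$, because they are governed by the largest weight of a representation of $\SL_2$. Our main step is an inequality governed instead by the \emph{mean} weight, which stays bounded, after normalisation, as $n$ grows. Heights adapted to the isotypic components of a representation were introduced by Y.~Benoist and J.-F.~Quint \cite{BQ}. For recent refinements of the method of \cite{EMM1}, see \cite{KMW} and \cite{KO}. Our Diophantine input is W.~M.~Schmidt's subspace theorem. The idea of applying it to an embedding of high degree, so that only the mean of a filtration matters, is due to G.~Faltings and G.~W\"ustholz \cite{FW}. For its use at generic algebraic points, compare \cite{BdS}.

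The results are stated in \S2. In \S3 they are deduced from two mean value estimates, and in \S4 these are reduced to an assertion about the theta series. That assertion is proved in \S\S5--8.

\heading{Definitions and statement of the main results.}

Fix $n\ge3$. For a positive definite real symmetric matrix $Q$ of order $n$, write $Q[v]=v^TQv$ and
$$
\zeta_Q(s)=\sum_{v\in\bbZ^n\setminus\{0\}}Q[v]^{-s}\quad(\Real s>n/2),\qquad
\Lambda_Q(s)=\pi^{-s}\Gamma(s)\zeta_Q(s).
$$
The function $\zeta_Q$ continues to $\bbC$ with a single pole, at $s=n/2$, and
$$
\Lambda_Q(s)=(\det Q)^{-1/2}\Lambda_{Q^{-1}}(n/2-s).
$$
Its non-trivial zeros lie in a vertical strip. The number $N(T)$ of them with $T\le\operatorname{Im}s\le2T$ has order $T\log T$. Let $N_0(T)$ count those on the line $\Real s=n/4$.

Let $S$ be the diagonal matrix with $\lceil n/2\rceil$ entries $1$ followed by $\lfloor n/2\rfloor$ entries $-1$. We call $Q$ \emph{self-dual} if $SQS=Q^{-1}$. In this case $\det Q=1$ and $\zeta_{Q^{-1}}=\zeta_Q$. Hence $\Lambda_Q$ is real on the critical line, as it is for every binary form of determinant one.

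Every positive definite $Q$ has a unique representation
$$
Q=(1+X)(1-X)^{-1},\qquad X=X^T,\quad\|X\|<1 .
$$
It is self-dual exactly when $SX=-XS$, that is, when $X$ consists of two off-diagonal blocks. We consider two families of forms.
\begin{itemize}
\item In the \emph{full family}, the parameters are the $n(n+1)/2$ free entries of $X$.
\item In the \emph{self-dual family}, the parameters are the $\lceil n/2\rceil\lfloor n/2\rfloor$ entries of the upper off-diagonal block.
\end{itemize}
A form is \emph{$\Delta$-generic} in its family if its parameters are algebraic numbers that are not annihilated by any non-zero rational polynomial of total degree at most $\Delta$.

For example, let $l>\Delta$ be an integer. As parameters one may take the numbers $n^{-1}p^{-1/l}$, with a different prime $p$ for each parameter. For $n=3$ this gives the self-dual form
$$
v_1^2+v_2^2-v_3^2+\frac{2(av_1+bv_2+v_3)^2}{1-a^2-b^2},\qquad a=\frac{2^{-1/l}}3,\quad b=\frac{3^{-1/l}}3 .
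$$

For every $n\ge3$ there is a number $\Delta=\Delta(n)$ for which the following two theorems hold.

\begin{theorem}\label{th1}
Let $Q$ be $\Delta$-generic in the self-dual family. Then for all large $T$
$$
N_0(T)\gg T\log T\qquad\text{and}\qquad N(T)-N_0(T)\gg T\log T .
$$
The first estimate remains true if only zeros of odd order are counted, each once.
\end{theorem}

\begin{theorem}\label{th2}
Let $Q$ be $\Delta$-generic in either family. Then for all large $T$
$$
\int_T^{2T}|\zeta_Q(n/4+it)|^2dt\asymp T\log T .
$$
\end{theorem}

Thus the exponent $n/2$ in (\ref{known}) is replaced by $1$. The number $\Delta(n)$ is computable, though very large. The implied constants depend on $Q$, and they are ineffective because of the subspace theorem.

\heading{Detection of zeros.}

Let $Q$ be $\Delta$-generic in one of the two families. Put $\varphi=\pi/2-1/T$ and
$$
F(t)=T^{-n/4}\Lambda_Q(n/4+it)e^{\varphi t},\qquad
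I(t,H)=\int_t^{t+H}F,\qquad J(t,H)=\int_t^{t+H}|F| .
$$
By Stirling's formula, $|F(t)|\asymp T^{-1/2}|\zeta_Q(n/4+it)|$ for $T\le t\le2T$. In this section we assume the estimates
\begin{equation}\label{two}
\int_{-\infty}^{\infty}|F(t)|^2dt\ll\log T,\qquad
\int_{-\infty}^{\infty}|I(t,H)|^2dt\ll H\quad(0<H\le1),
\end{equation}
and deduce both theorems from them. The first estimate already gives the upper bound in Theorem~\ref{th2}.

Choose one vector from each pair $\pm v$ of primitive integer vectors. Let $\cN$ be the set of chosen vectors with $S[v]\ne0$. By lattice point counting,
\begin{equation}\label{count}
\sum_{v\in\cN,\ Q[v]\le N}Q[v]^{-n/2}\sim c_Q\log N,\qquad
\sum_{v\ne0,\ S[v]=0}Q[v]^{-n/2}<\infty,
\end{equation}
where $c_Q>0$.

\begin{lemma}\label{indep}
If $Q'[v]=Q'[v']$ for all self-dual $Q'$, then $v'=\pm v$. If $v_i,v'_i\in\cN$ and $\prod_{i\le k}Q'[v_i]=\prod_{i\le l}Q'[v'_i]$ for all self-dual $Q'$, then the two lists of vectors agree up to order.
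\end{lemma}

\begin{proof}
Let $\xi$ be a real unit vector with $S[\xi]=0$, and put $\xi'=S\xi$. The form $Q'=1+(r-1)\xi\xi^T+(r^{-1}-1)\xi'\xi'^T$ is self-dual, and $Q'[v]=r(\xi\cdot v)^2+O(1)$ as $r\to\infty$. The complex cone $S[\xi]=0$ is irreducible, it spans $\bbC^n$, and its real points are Zariski dense. This proves the first assertion. In the second, it shows that $k=l$ and that $\prod(\xi\cdot v_i)^2=\prod(\xi\cdot v_i')^2$ on the cone. By cancellation and induction, it suffices to find a vector $v'_i$ parallel to $v_1$.

Suppose $n\ge4$. The section of the cone by $\xi\cdot v_1=0$ is a non-degenerate quadric cone in $n-1\ge3$ variables. It is therefore irreducible and spans the hyperplane. Some $\xi\cdot v'_i$ vanishes on it, and this $v_i'$ is parallel to $v_1$.

Suppose $n=3$. The forms $Q'[v]=S[v]+2(z\cdot v)^2$ with $S[z]=-1$ are self-dual, so the assumed identity holds on the complex quadric $S[z]=-1$. The plane $z\cdot v_1=(-S[v_1]/2)^{1/2}$ cuts this quadric in a non-degenerate conic, on which $Q'[v_1]=0$. Hence some $z\cdot v_i'$ is constant on the conic, and this $v'_i$ is parallel to $v_1$.
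\end{proof}

\begin{lemma}\label{moments}
Let $k_0\ge4$ and $\Delta\ge nk_0$. There is $\varepsilon>0$ such that the following holds for $N=T^\varepsilon$ and large $T$.

{\rm(a)} If $0<Q[v]\le N$ and $v'\ne0,\pm v$, then $|\log(Q[v]/Q[v'])|\ge T^{-1/4}$.

{\rm(b)} Consider a product of at most $k_0$ factors, each of which is a sum $\sum_{v\in\cN,\,Q[v]\le N}c_vQ[v]^{-it}$ with $c_v\ll1$, or the conjugate of such a sum. Its mean over any interval of length $T$ equals, up to $O(T^{-1/2})$, its expectation when the $Q[v]^{-it}$ are replaced by independent variables uniform on the unit circle.
\end{lemma}

\begin{proof}
A difference $\prod Q[v_i]-\prod Q[v'_i]$, with at most $k_0$ factors on each side, is a rational function of the parameters. Its numerator has degree at most $nk_0$. In the non-diagonal cases that occur in (a) and (b), it is non-zero by Lemma~\ref{indep} and genericity. If all the values are at most $2N$, it lies in a fixed number field, has bounded denominator, and has conjugates $O(N^{k_0})$. So its absolute value is $\gg N^{-C}$ for some $C=C(Q,k_0)$. For small $\varepsilon$ this gives (a), and termwise integration gives (b).
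\end{proof}

The absolute constant $k_0$ will be chosen below. By (a), after decreasing $\varepsilon$, the mean square of any such short sum over pairwise non-opposite vectors is also given by its diagonal, up to $O(T^{-1/2})$. Put
$$
P(s)=\sum_{v\in\cN,\ Q[v]\le N}Q[v]^{-s}.
$$
The next lemma follows the method of \cite{RS}.

\begin{lemma}\label{first}
We have $\displaystyle\int_{9T/8}^{15T/8}|\zeta_Q(n/4+it)|\,dt\gg T\sqrt{\log T}$.
\end{lemma}

\begin{proof}
Let $5T/4\le t_0\le7T/4$ and $0<Q[v]\le N$. Moving the contour to $\Real s=n$ and integrating termwise, we get
\begin{multline*}
\frac1{\sqrt{\pi T}}\int_{-\infty}^\infty\zeta_Q(n/4+it)Q[v]^{it}e^{-(t-t_0)^2/T}dt\\
=\sum_{v'\ne0}Q[v']^{-n/4}\Bigl(\frac{Q[v]}{Q[v']}\Bigr)^{it_0}
\exp\Bigl(-\frac T4\log^2\frac{Q[v]}{Q[v']}\Bigr)+O(e^{-T}).
\end{multline*}
By Lemma~\ref{moments}(a), the right side is $2Q[v]^{-n/4}+O(T^{-10})$. Multiply by $Q[v]^{-n/4}$, sum over $v\in\cN$, and integrate over $t_0$. The resulting weight in $t$ is at most $1$, and it is negligible outside $[9T/8,15T/8]$. So by (\ref{count}) and H\"older's inequality on this interval,
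$$
T\log T\ll\int|\zeta_QP|\le\Bigl(\int|\zeta_Q|\Bigr)^{1/2}\Bigl(\int|\zeta_Q|^2\Bigr)^{1/4}\Bigl(\int|P|^4\Bigr)^{1/4}.
$$
The last two integrals are $O(T\log T)$ and $O(T\log^2T)$, by (\ref{two}) and Lemma~\ref{moments}(b).
\end{proof}

Cauchy's inequality now gives the lower bound in Theorem~\ref{th2}.

\medskip
\noindent{\it Zeros on the line.} Let $Q$ be self-dual, so that $F$ is real. We compare $J$ and $|I|$, as in \cite{Sel}. By Lemma~\ref{first} and (\ref{two}),
$$
\int_T^{2T-1}J\,dt\gg H\sqrt{T\log T},\qquad
\int_T^{2T-1}|I|\,dt\ll\sqrt{TH},\qquad
\int_{-\infty}^\infty J^2dt\ll H^2\log T .
$$
Take $H=A/\log T$ with a large constant $A$. Let $\mathcal E$ be the set of $t\in[T,2T-1]$ with $J(t,H)>|I(t,H)|$. Then $\int_{\mathcal E}J\gg H\sqrt{T\log T}$, and Cauchy's inequality shows that $\mathcal E$ has measure $\gg T$. For each $t\in\mathcal E$ the function $F$ changes sign in $(t,t+H)$. So it has $\gg T/H\gg T\log T$ changes of sign in $[T,2T]$.

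\medskip
\noindent{\it Zeros off the line.} Let $\kappa=A/\log T$, with a new constant $A$. For $|z-1|\le1/2$ put
$$
G_t(z)=(\kappa/c_Q)^{1/2}P(n/4+\kappa z+it),
$$
and regard $t$ as uniformly distributed in $[T,2T]$. By (\ref{count}), the mean of $G_t(z)\overline{G_t(z')}$ tends to $\int_0^{\varepsilon A}e^{-(z+\bar z')y}dy$ as $T\to\infty$. The individual coefficients of $G_t$ tend to zero uniformly. So, by Lemma~\ref{moments}, if $T\to\infty$ and then $A\to\infty$, the mixed moments of order at most $k_0$ of $(G_t(1),G'_t(1))$ tend to those of a fixed non-degenerate complex Gaussian pair $(g,g')$. Moreover, by Cauchy's formula, the fourth moment of $M_t=\max_{|z-1|\le1/4}|G_t(z)|$ is bounded by an absolute constant.

For $0<\eta<1$, the open event $\{|g|<\eta,\ |g'|>1\}$ has probability at least $c_0\eta^2$, with $c_0$ absolute. Fix an absolute $\eta<1/24$ so small that the event $M_t>(288\eta)^{-1}$, which has probability $O(\eta^4)$, has probability below $c_0\eta^2/4$. A Gaussian law is determined by its moments. So for a suitable absolute $k_0$, and for large $A$ and $T$, the conditions
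$$
|G_t(1)|<\eta,\qquad|G_t'(1)|>1,\qquad M_t\le(288\eta)^{-1}
$$
hold together with probability at least $c_0\eta^2/4$. On the circle $|z-1|=3\eta$ they imply
\begin{equation}\label{rouche}
|G_t(z)-G'_t(1)(z-1)|\le\eta+32M_t(3\eta)^2\le2\eta,\qquad|G_t'(1)(z-1)|>3\eta .
\end{equation}

Write $\zeta_Q(s)/(2\zeta(2s))=P(s)+P_0(s)+R(s)$. Here $P_0$ is the sum over the chosen primitive vectors with $S[v]=0$ and $Q[v]\le N$. By (\ref{count}), $P_0$ has bounded mean square for $\Real s\ge n/4$. The function $R(s)e^{s^2/T^2}(s-n/2)/s$ is holomorphic for $n/4\le\Real s\le n$. The integral of its squared modulus is $O(T\log T)$ on $\Real s=n/4$, where $|\zeta(2s)|\asymp1$, and it is $O(TN^{-n})$ on $\Real s=n$. By the convexity of such integrals,
$$
\frac\kappa T\int_T^{2T}|R(n/4+\kappa z+it)|^2dt\ll Ae^{-2\varepsilon A/3}\qquad(|z-1|\le1/2).
$$
Take $A$ large, and then $T$ large. By Cauchy's formula, $(\kappa/c_Q)^{1/2}|P_0+R|<\eta$ on the whole circle, except with probability at most $c_0\eta^2/8$. By (\ref{rouche}) and Rouch\'e's theorem, there is a set of $t$ of measure $\gg T$ for which $\zeta_Q$ has a zero within $3\eta\kappa$ of $n/4+\kappa+it$. This gives $\gg T/\kappa$ zeros to the right of the critical line.

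It remains to prove (\ref{two}).

\medskip
{\bf Notation} for the remaining sections.
\begin{itemize}
\item $\Theta(z)=\sum_{v\in\bbZ^n}e^{\pi izQ[v]}$ for $\operatorname{Im}z>0$.
\item $\ga(t)=\diag(e^{t/2},e^{-t/2})$ and $\gu(x)=\bigl(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\bigr)$. Thus
$$\ga(\tau)\gu(x')\ga(t)\gu(x)=\ga(t+\tau)\gu(x+e^{-t}x').$$
From \S5 on, $t$ denotes this parameter and not the ordinate of $s$.
\item A vector in a representation of $\SL_2(\bbR)$ has \emph{spin} $j$ if it lies in the sum of the irreducible summands of dimension $2j+1$. The operator $\jj$ multiplies such vectors by $j$. A vector has \emph{weight} $w$ if $\ga(t)$ multiplies it by $e^{wt}$.
\item For a lattice $\cL$ in a normed space, $\alpha(\cL)$ is the reciprocal of the first minimum, and $\mu(\cL)$ is the last minimum.
\item If $e^\tau$ is an integer, $\E$ denotes the mean over $x\in[0,1)\cap e^{-\tau}\bbZ$. For a function of $\ga(\tau)\gu(x)$ that changes by a bounded factor under bounded left translations, this mean is comparable to $\int_0^1dx$.
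\end{itemize}
Besides Minkowski's theorems, we use two facts from the geometry of numbers (see \cite{Cas}). First, $\alpha(\cL)\asymp\mu(\cL^*)$, where the dual lattice carries the dual norm. Second, $\mu(\cL)\ll\mu(\cL')+\mu(\cL/\cL')$ for a primitive sublattice $\cL'$, where $\cL/\cL'$ carries the quotient norm. The constants depend only on the dimension.

\heading{The main assertion.}

\begin{theorem}\label{th3}
Let $Q$ be $\Delta$-generic in either family. Uniformly for $U\ge1/2$ and $0<y\le1$,
$$
\frac1U\int_U^{2U}\max_{y/2\le y'\le2y}|\Theta(x+iy')|^2dx\ll y^{-n/2}.
$$
\end{theorem}

The right side has the order of the diagonal contribution. Let us derive (\ref{two}). For $\Real z>0$ put $\theta(z)=\Theta(iz)-1-(\det Q)^{-1/2}z^{-n/2}$. Then
$$
\Lambda_Q(s)e^{-i\varphi s}=\int_0^\infty\theta(re^{i\varphi})r^{s-1}dr\qquad(0<\Real s<n/2).
$$
Hence $F(t)=e^{i\varphi n/4}\int f(\xi)e^{i\xi t}d\xi$, where $f(\xi)=(e^\xi/T)^{n/4}\theta(e^{\xi+i\varphi})$. We claim that
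\begin{equation}\label{local}
\int_\xi^{\xi+1}|f|^2\ll\min(1,Te^{-|\xi|}).
\end{equation}
Indeed, $|\Theta(ire^{i\varphi})|=|\Theta(r\cos T^{-1}+ir\sin T^{-1})|$. So the range $0\le\xi\le\log T$ is covered by Theorem~\ref{th3}. The range $\xi\ge\log T$ is covered by the bound $\Theta(x+iy)-1\ll e^{-cy}$ for $y\gg1$. The transformation law of $\Theta$ interchanges $(\xi,Q)$ and $(-\xi,Q^{-1})$. The form $Q^{-1}$ corresponds to $-X$, so it is also $\Delta$-generic. This proves (\ref{local}).

By Plancherel's theorem,
$$
\int|F|^2=2\pi\int|f|^2\ll\log T,\qquad
\int|I(t,H)|^2dt\ll\int|f(\xi)|^2\min(H^2,\xi^{-2})\,d\xi\ll H .
$$
These are the estimates (\ref{two}).

\heading{A lattice attached to the theta series, and its Diophantine property.}

Let $G=\mathrm{Sp}_{2n}(\bbR)$ act on $\bbR^n\oplus\bbR^n$. Embed $\SL_2(\bbR)$ in $G$ as the matrices with scalar $n\times n$ blocks, and put $h_Q=\diag(Q^{-1/2},Q^{1/2})$. For an even integer $m$, put
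$$
\varrho=\frac{n^2(m+n+1)}{2m(n^2+n-2)} .
$$
Since $n\ge3$, the limit of $\varrho$ as $m\to\infty$ is less than $1/2$. So we can fix $m=m(n)$ and an irrational number $m_0$ with
\begin{equation}\label{m0}
(1/2+\varrho)m+2n+4<m_0<m .
\end{equation}

Let $V\subset(\bbR^{2n})^{\otimes nm}$ be the irreducible representation of $G$ generated by $(e_1\wedge\dots\wedge e_n)^{\otimes m}$. Its highest weight is $(m,\dots,m)$. We give it the Euclidean structure of the tensor power. Let $V_\bbZ$ be the lattice of integral tensors in $V$. It is stable under $\mathrm{Sp}_{2n}(\bbZ)$, and it has a basis of eigenvectors of the diagonal torus.

The spins in $V$ are integers with $0\le j\le nm/2$. We write $v_j$ for the component of $v$ of spin $j$. The space $V^{(w)}$ of vectors of weight $w$ is rational and stable under $h_Q$. Put
$$
\cL_Q=h_QV_\bbZ,\qquad\delta_b=e^{(m_0-\jj)b}.
$$
The operators $\delta_b$ commute with $\SL_2(\bbR)$.

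By reduction theory \cite{Bor}, every $g\in G$ can be written as
\begin{equation}\label{red}
g=g_0a\gamma,\qquad a=\diag(a_1,\dots,a_n,a_1^{-1},\dots,a_n^{-1}),\quad0<a_1\le\dots\le a_n\le1,
\end{equation}
where $\gamma\in\mathrm{Sp}_{2n}(\bbZ)$ and $g_0$ lies in a fixed compact set $G_0\subset G$.

\begin{lemma}\label{theta}
If $y=e^{-t}$, then $y^{n/2}|\Theta(x+iy)|^2\ll\alpha(\ga(t)\gu(x)\cL_Q)^{1/m}$.
\end{lemma}

\begin{proof}
In $|\Theta|^2$, fix the difference $v$ of the two summation variables and apply Poisson summation in the remaining variable. This gives
$$
y^{n/2}|\Theta|^2\ll\sum_{v,v'\in\bbZ^n}\exp\Bigl(-\frac\pi2\bigl(yQ[v]+y^{-1}Q^{-1}[v'+xQv]\bigr)\Bigr)
=\sum_{\xi\in g\bbZ^{2n}}e^{-\pi|\xi|^2/2},
$$
where $g=\ga(t)\gu(x)h_Q$. By (\ref{red}) the last sum is $O((a_1\cdots a_n)^{-1})$. The lattice $gV_\bbZ$ contains the vector $g_0a(e_1\wedge\dots\wedge e_n)^{\otimes m}$, whose length is $\asymp(a_1\cdots a_n)^m$.
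\end{proof}

\begin{lemma}\label{slope}
Let $\Delta$ be large in terms of $n$, and let $W\subset V^{(w)}$ be a subspace defined over $\mathbb Q$. Let $r_j$ be the dimension of the space of $v\in W$ such that $h_Qv$ has no component of spin less than $j$. Then
$$
\sum_{j\ge|w|}(r_j-r_{j+1})(j^2-w^2)\le\varrho m^2\dim W .
$$
\end{lemma}

\begin{proof}
For a complex symmetric matrix $B$, let $E_B$ and $F_B$ be the operators on $V\otimes\bbC$ given by the Lie algebra elements $\bigl(\begin{smallmatrix}0&B\\0&0\end{smallmatrix}\bigr)$ and $\bigl(\begin{smallmatrix}0&0\\B&0\end{smallmatrix}\bigr)$. Then $E_B^*=F_{\bar B}$. Put
$$
C(B)=\tfrac12(E_BE_B^*+E_B^*E_B),\qquad
\widetilde C(B)=\tfrac12(E_BF_{B^{-1}}+F_{B^{-1}}E_B).
$$
On vectors of weight $w$ and spin $j$, the operator $\widetilde C(1)$ equals $c_j=j(j+1)-w^2$. Also $\widetilde C(Q)=h_Q^{-1}\widetilde C(1)h_Q$. Hence, for $B=Q$, the kernel of $\prod_{i\ge j}(\widetilde C(B)-c_i)$ on $W\otimes\bbC$ has dimension $r_j$.

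The condition that this kernel have dimension at least $r_j$ is the vanishing of certain minors. They are rational functions of the parameters, with rational coefficients, and their degrees are bounded in terms of $n$ alone. By genericity they vanish identically. So the kernel has dimension at least $r_j$ for every invertible $B=(1+X)(1-X)^{-1}$ with complex parameters in the given family.

We apply this to random unitary symmetric matrices $B$. For the full family take $B=kk^T$, with $k$ uniform in $\mathrm U(n)$. For the self-dual family take $B=S^{1/2}(kSk^T)S^{1/2}$, with $k$ uniform in $\mathrm{SO}(n)$ and $S^{1/2}$ diagonal; then $SBS=B^{-1}$. In both cases $B+1$ is almost surely invertible, so $B$ has the required form. Since $B^{-1}=\bar B$, the operator $\widetilde C(B)=C(B)$ is Hermitian. Choose an orthonormal basis of $W\otimes\bbC$ adapted to the flag of kernels. With $\Pi$ the orthogonal projection onto $W\otimes\bbC$, we obtain
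\begin{equation}\label{trace}
\sum_{j\ge|w|}(r_j-r_{j+1})c_j\le\tr(\Pi\,C(B)).
\end{equation}

We now average over $B$. Give the symmetric matrices the inner product $\tr(B\bar B')$. The group $\mathrm U(n)$ acts irreducibly on them, and $\mathrm{SO}(n)$ acts irreducibly on those of trace zero. By Schur's lemma, the covariance operator of $B$ is $2/(n+1)$ in the first case. In the second case, since $|\tr S|\le1$, it has one eigenvalue at most $1/n$, and the others are at most $2n/(n^2+n-2)$. So in both cases the mean of $C(B)$ is at most
$$
\frac{2n}{n^2+n-2}\sum_iC(B_i),
$$
where $(B_i)$ is any orthonormal basis of the symmetric matrices.

The Casimir operator of $G$ for the trace form is the sum of $2\sum_iC(B_i)$ and of the Casimir operator of the block diagonal subalgebra. The latter is positive semidefinite. On $V$ the Casimir operator of $G$ is the scalar
$$\tfrac12\sum_{i\le n}m(m+2i)=\tfrac12nm(m+n+1).$$
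Hence the mean of $C(B)$ is at most $\varrho m^2$, and the lemma follows from (\ref{trace}).
\end{proof}

We use the subspace theorem in the following form \cite{Sch}. If $L_1,\dots,L_k$ are independent linear forms in $k\ge2$ variables with algebraic coefficients, and $\epsilon>0$, then the solutions $v\in\bbZ^k$ of $\prod|L_i(v)|\le|v|^{-\epsilon}$ lie in finitely many proper rational subspaces.

\begin{lemma}\label{dioph}
For every $t\ge0$ and every non-zero $v\in\cL_Q$ of weight $w$,
$$
\max_je^{-(j^2-w^2)t/m}|v_j|\gg e^{-(\varrho m+1/2)t}.
$$
\end{lemma}

\begin{proof}
Otherwise there is a sequence of pairs $(v,t)$, with $0\ne v\in V_\bbZ\cap V^{(w)}$ and $t\to\infty$, such that
$$
|(h_Qv)_j|\le\exp\bigl(((j^2-w^2)/m-\varrho m-1/2)t\bigr)\quad\text{for all }j .
$$
Let $W$ be a rational subspace of least dimension $k$ that contains $v$ for infinitely many pairs. For each $j$, choose $r_j-r_{j+1}$ algebraic coordinates of $(h_Qv)_j$ that are independent on the $j$th graded piece of the flag in Lemma~\ref{slope}. Together they are $k$ independent linear forms on $W$. By Lemma~\ref{slope}, their product is $O(e^{-kt/2})$, while $|v|\le e^{O(t)}$. For $k=1$ this is impossible. For $k\ge2$ the subspace theorem contradicts the minimality of $k$.
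\end{proof}

\heading{Auxiliary statements on horocycle averages.}

\begin{lemma}\label{spin}
Let $v_1,\dots,v_l$ be non-zero vectors of spins $\nu_1,\dots,\nu_l$ in a fixed representation. Fix $\lambda_i\ge0$, and put $\lambda=\sum\lambda_i\nu_i$. Then for $\tau\ge0$
$$
\int_0^1\prod_i|\ga(\tau)\gu(x)v_i|^{-\lambda_i}dx\ll(1+\tau)e^{-\tau\min(\lambda,1-\lambda)}\prod_i|v_i|^{-\lambda_i}.
$$
\end{lemma}

\begin{proof}
Project $v_i$ onto an irreducible summand in which it is largest. There it is a symmetric product of $2\nu_i$ vectors of $\bbC^2$, and the norm of such a product is comparable to the product of the norms. For a unit vector $z\in\bbC^2$ there is $x_0\in[0,1]$ such that
$$|\ga(\tau)\gu(x)z|\gg e^{\tau/2}(|x-x_0|+e^{-\tau})\qquad(0\le x\le1).$$
By H\"older's inequality it remains to estimate $e^{-\lambda\tau}\int_0^1(|x-x_0|+e^{-\tau})^{-2\lambda}dx$, and this gives the stated bound.
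\end{proof}

The next lemma is a form of the argument of \cite[\S5]{EMM1}. Let $\cL$ be a lattice in a Euclidean space of dimension $D$. For $1\le k\le D$, let $\omega_k(\cL)$ be a shortest non-zero exterior product of $k$ lattice vectors. Put $\alpha_k=|\omega_k|^{-1}$ and $\alpha_0=1$. For $K>1$ define
$$
\cA(\cL)=\max_{1\le k\le D}K^k\alpha_k(\cL)^{1/k}.
$$
By Minkowski's theorem, $\cA\asymp\alpha$, with constants depending on $K$ and $D$.

\begin{lemma}\label{unique}
Let $M$ be a linear map with $\|M^{\pm1}\|\le R$, and let $K>R^D$. Suppose that the maximum defining $\cA(M\cL)$ is attained at $k$. Then
$$
\cA(M\cL)=K^k|M\omega_k(\cL)|^{-1/k}.
$$
If $k<D$, then the $(k+1)$st minimum of $\cL$ is $\gg_DK^2R^{-2}$ times the $k$th.
\end{lemma}

\begin{proof}
For the lattice $M\cL$ we have $\alpha_l\le K^{-l^2}\cA^l$ for $0\le l\le D$, with equality at $l=k$. Hence $\alpha_{k-i}\alpha_{k+i}\le K^{-2i^2}\alpha_k^2$. With $i=1$ and Minkowski's second theorem, this gives the last assertion.

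Next, $|M\omega_k(\cL)|\le R^{2k}|\omega_k(M\cL)|$. Suppose these two products span different subspaces. The product of the covolumes of two sublattices is at least the product of the covolumes of their intersection and their sum \cite[Lemma 5.6]{EMM1}. So $\alpha_{k-i}\alpha_{k+i}\ge R^{-2k}\alpha_k^2$ for some $i\ge1$, which contradicts $K>R^D$. Thus the subspaces coincide, and the two products agree up to sign.
\end{proof}

The $k$th exterior power of a representation splits according to the spins $j_1,\dots,j_k$ of the factors. Call $\ell=\sum j_i$ the \emph{level} of such a part. Each part splits further according to its own spin $\nu$, and $\nu\le\ell$. By a \emph{component} of a $k$-vector we mean a component in this double decomposition.

\begin{lemma}\label{coarse}
Fix $\epsilon>0$ and finitely many integers $d_i\ge0$. Let $\cL$ be any lattice in the space of tuples $(p_i)$ of real polynomials with $\deg p_i\le d_i$. For an interval $I$ and real numbers $\kappa_i$, let $\mu(I,\kappa)$ be the last minimum of $\cL$ for the norm $\max_ie^{\kappa_i}\sup_I|p_i|$. Then for $\tau\ge0$
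$$
\frac1{|I|}\int_I\mu\bigl([x,x+e^{-\tau}|I|],\kappa\bigr)^{1/m}dx\ll e^{\epsilon\tau}\mu(I,\kappa')^{1/m},
\qquad\kappa_i'=\kappa_i-\tau\min(d_i/2,m).
$$
The constant does not depend on $\cL$, $I$, $\kappa$ or $\tau$.
\end{lemma}

\begin{proof}
Take the direct sum of irreducible representations of spins $j_i=d_i/2$, with lowest weight vectors $v_i^-$. Identify a linear functional $p$ on it with the tuple of polynomials $p_i(x)=p(\gu(-x)v_i^-)$. Since $\ga(-\tau)v_i^-=e^{j_i\tau}v_i^-$,
\begin{equation}\label{dual}
\text{the norm dual to }|\ga(\tau)\gu(x)v|\text{ is comparable to }\max_ie^{j_i\tau}\sup_{[x,x+e^{-\tau}]}|p_i| .
\end{equation}
Rescale $I$ to $[0,1]$ and absorb $\kappa'$ into the lattice. By duality, the assertion becomes
\begin{equation}\label{coarse2}
\int_0^1\alpha(M_{\tau,x}\cL')^{1/m}dx\ll e^{\epsilon\tau}\alpha(\cL')^{1/m},
\qquad M_{\tau,x}=e^{\tau(\jj-m)_+}\ga(\tau)\gu(x),
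\end{equation}
for all lattices $\cL'$.

Let $\omega$ be a $k$-vector whose largest component has level $\ell$ and spin $\nu$. The first factor of $M_{\tau,x}$ multiplies this component by at least $e^{\tau(\ell-km)_+}$. Since $\nu\le\ell$, Lemma~\ref{spin} gives
$$\E|M_{\tau,x}\omega|^{-1/km}\ll(1+\tau)|\omega|^{-1/km}$$
whenever $e^\tau$ is an integer. By Lemma~\ref{unique}, with $K$ large in terms of $\tau$,
$$
\E\cA(M_{\tau,x}\cL')^{1/m}\le C(1+\tau)\cA(\cL')^{1/m},
$$
where $C$ does not depend on $\tau$ or $K$. Fix such a $\tau$ with $C(1+\tau)\le e^{\epsilon\tau}$. Iteration proves (\ref{coarse2}) for all multiples of this $\tau$, and hence for all $\tau\ge0$.
\end{proof}

Lemma~\ref{coarse} loses a small power. The next lemma gives a strict contraction, at the price of applying a suitable $\delta_\beta$. It concerns the representation $V$ of \S5.

\begin{lemma}\label{contr}
Let $\epsilon>0$. There is a positive integer $B$ such that the following holds for every sufficiently small $\eta>0$ and every sufficiently large $\tau$ (in terms of $\eta$) with $e^\tau$ an integer. Every non-zero decomposable $\omega\in\bigwedge^kV$, $1\le k\le\dim V$, satisfies at least one of two conditions.

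{\rm(a)} For some integer $\beta\in[0,\tau]$,
$$\E|\ga(\tau)\gu(x)\omega|^{-1/km}\le\frac{\epsilon}{1+\tau}\,|\delta_\beta\omega|^{-1/km}.$$

{\rm(b)} The vector $\omega/|\omega|$ is within $\eta$ of an $\SL_2(\bbR)$-invariant decomposable unit vector, and
$$\E|\ga(\tau)\gu(x)\omega|^{-1/km}\le\epsilon\,|\delta_{-B}\omega|^{-1/km}.$$
\end{lemma}

\begin{proof}
Here $c$ denotes positive constants that depend only on $V$ and $m_0$. The operator $\delta_\beta$ multiplies a component of level $\ell$ by $e^{(km_0-\ell)\beta}$. Since $m_0$ is irrational, $|\ell-km_0|\ge c$. Call a component \emph{high} if $\ell>km_0$, and \emph{low} otherwise.

An invariant decomposable vector represents an invariant subspace. Such a subspace is the sum of its parts of pure spin, so the vector has a single level. Also, by compactness, a decomposable unit vector whose components of positive spin are all small is close to an invariant decomposable unit vector.

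Choose the integer $\beta\in[0,\tau]$ that minimises $|\delta_\beta\omega|$. Normalise so that $\omega'=\delta_\beta\omega$ has length one. If $\beta>0$, then $|\delta_{-1}\omega'|\ge1$, so $\omega'$ has a high component of length at least $c$. Similarly, if $\beta<\lfloor\tau\rfloor$, then $\omega'$ has a low component of length at least $c$. For every component $\omega'_i$, of level $\ell_i$ and spin $\nu_i$,
\begin{equation}\label{comp}
|\ga(\tau)\gu(x)\omega|\ge e^{(\ell_i-km_0)\beta}|\ga(\tau)\gu(x)\omega_i'| .
\end{equation}

{\it Case 1: $\beta=\lfloor\tau\rfloor$.} Apply (\ref{comp}) and Lemma~\ref{spin} to the high component. The mean in (a) is $\ll(1+\tau)e^{-c\tau}$, because
$$
\frac{\ell-km_0}{km}+\min\Bigl(\frac\nu{km},1-\frac\nu{km}\Bigr)\ge\min\Bigl(\frac{\ell-km_0}{km},\,1-\frac{m_0}m\Bigr)\ge c .
$$

{\it Case 2: $0<\beta<\lfloor\tau\rfloor$.} Now $\omega'$ has both a low component $\omega_1'$ and a high component $\omega_2'$ of length at least $c$. So it is not close to a vector of a single level. Therefore it has a component $\omega_3'$ of positive spin and of length at least $c$; this may be one of the first two. Choose $\vartheta_1,\vartheta_2\ge0$ and $\vartheta_3\ge c$ with $\sum\vartheta_i=1$ and $\sum\vartheta_i\ell_i=km_0$. The weighted geometric mean of the inequalities (\ref{comp}) is
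$$
|\ga(\tau)\gu(x)\omega|\ge\prod_{i\le3}|\ga(\tau)\gu(x)\omega_i'|^{\vartheta_i}.
$$
In Lemma~\ref{spin} we then have $\lambda=\sum\vartheta_i\nu_i/km\in[c,m_0/m]$. So the mean is again $\ll(1+\tau)e^{-c\tau}$.

{\it Case 3: $\beta=0$.} Then $\omega=\omega'$ has a low component of length at least $c$. Suppose first that $\omega$ is not within $\eta$ of an invariant decomposable unit vector. Then it has a component of positive spin and of length $\gg_\eta1$. Take the geometric mean for these two components, with a weight on the second that is positive and small enough for the mean level to be at most $km_0$. As in Case 2, the mean is $\ll_\eta(1+\tau)e^{-c\tau}$.

In all the cases so far, (a) holds for large $\tau$. Suppose finally that $\beta=0$ and that $\omega$ is within $\eta$ of an invariant decomposable unit vector. For small $\eta$ the level of that vector is low, so $|\delta_{-B}\omega|\le e^{-cB}+\eta e^{O(B)}$. Projection onto the invariant vectors gives $|\ga(\tau)\gu(x)\omega|\ge1/2$. Hence (b) holds if $B$ is large and $\eta$ is small in terms of $B$.
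\end{proof}

\heading{Estimation on the boundary.}

Lemma~\ref{contr} will give a recurrence for the lattices $\delta_b\ga(t)\gu(x)\cL_Q$ in the region $0\le b\le t$. This recurrence is of no use far beyond $b=t$, because there the rational vector of highest weight becomes exponentially short. We therefore need a separate estimate on the boundary $b=t$. We obtain it by adjoining the rational weight spaces one at a time. The times at which they are adjoined are dictated by the following elementary inequality.

\begin{lemma}\label{numeric}
Let $u\ge0$ and $j\ge|w|$ be real numbers. For $h\ge1$, let $L(h)$ be the length of $[-j,j]\cap[\frac{u-h}2,\frac{u+h}2]$. Put $h_0=\max(1,|2w-u|)$ and $h_0'=\min(h_0,u+2)$. Then
$$
2j+(j-w)u-(h'_0-1)L(h_0)-\int_{h_0'}^{u+2}\min\Bigl(\frac{L(h)}2,1\Bigr)dh\le j^2-w^2+\frac12 .
$$
\end{lemma}

\begin{proof}
Put $p=2j-u$, $q=2j+u$ and $y=2w-u$. Then $-q\le y\le p\le q$. For $h\ge h_0$ we have $2L(h)=\min(h,p)+\min(h,q)$. Let $Z$ be the left side minus $j^2-w^2$. Then
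$$
Z=p+u-\frac{p^2-y^2}4-(h_0'-1)L(h_0)-\int_{h_0'}^{u+2}\min(L/2,1)\,dh,
$$
and we must show that $Z\le1/2$.

{\it Suppose $q<1$.} Then $h_0=1$ and $L=2j$. The left side of the lemma equals $j-wu$, and $j-wu\le j(1+u)\le(1-u^2)/2$.

{\it Suppose $q\ge1$ and $h_0\le u+2$.} Then $h_0\le q$. We claim that
$$
\int_{h_0}^{u+2}(1-L/2)_+\,dh\le R:=\int_{h_0}^\infty\Bigl(1-\frac{\min(h,p)+h}4\Bigr)_+dh .
$$
The integrands agree for $h\le q$. If $q<u+2$, that is, if $j<1$, then the range $h\ge q$ contributes $2(1-j)^2$ to each side. This proves the claim, and so
$$
Z\le p-2+h_0+\frac{h_0^2-p^2}4-(h_0-1)L(h_0)+R .
$$
Write $L=L(h_0)$. If $p\le h_0$, then $L=(p+h_0)/2$ and $R\le(2-L)^2/2$. If $p\ge h_0$, then $L=h_0$ and $R\le((2-h_0)^2+(2-p)^2)/4$. In both cases substitution gives $Z\le L-L^2/2\le1/2$.

{\it Suppose $h_0=|y|>u+2$.} If $p\ge h_0$, then $L(h_0)=h_0$ and $p-p^2/4\le h_0-h_0^2/4$. So $Z\le u(1-h_0)\le0$. If $p<h_0$, then $L(h_0)=(p+h_0)/2\ge h_0-u>2$. So $Z=\frac12(q-h_0)(1-L(h_0))\le0$.
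\end{proof}

\begin{lemma}\label{boundary}
Uniformly for $t\ge1$ and $U\ge1/2$,
$$
\frac1U\int_U^{2U}\alpha\bigl(\delta_t\ga(t)\gu(x)\cL_Q\bigr)^{1/m}dx\ll1 .
$$
\end{lemma}

\begin{proof}
Split $V$ into irreducible representations of $\SL_2(\bbR)$, of spins $j_i$. Identify the dual of $V$ with tuples of polynomials, as in Lemma~\ref{coarse}. Let $\cP^{(w)}$ be the space of tuples $(c_ix^{j_i-w})$, where $c_i=0$ if $j_i<|w|$. It is dual to $V^{(-w)}$. The dual lattice $\cL_Q^*$ is the direct sum of its intersections $\cL^{(w)}$ with these spaces. By Lemma~\ref{dioph} and duality,
\begin{equation}\label{graded}
\mu(\cL^{(w)})\ll e^{(\varrho m+1/2)t}\quad\text{for the norm}\quad\max_ie^{(j_i^2-w^2)t/m}|c_i| .
\end{equation}
Let $\mu(x)$ be the last minimum of $\cL_Q^*$ for the norm $\max_ie^{2j_it}\sup_{[x,x+e^{-t}]}|p_i|$. By (\ref{dual}), it suffices to prove that
\begin{equation}\label{goal}
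\frac1U\int_U^{2U}\mu(x)^{1/m}dx\ll e^{m_0t/m}.
\end{equation}

Define $u\ge0$ by $e^{ut}=2U$. List the integers $|w|\le nm/2$ as $w_1,\dots,w_R$, in non-decreasing order of $|2w/m-u|$. Put
$$
h_r=\min\bigl(u+2,\ \max(1,|2w_r/m-u|)\bigr),\qquad h_{R+1}=u+2,
$$
and $I_r(x)=[x,x+e^{(u+1-h_r)t}]$. Note that $h_{R+1}-h_1\le n+2$.

The numbers $w_1,\dots,w_r$ form a set of consecutive integers. So the $i$th coordinate of $\cP_r=\bigoplus_{l\le r}\cP^{(w_l)}$ either vanishes, or consists of the polynomials of degree at most $d_{i,r}$ multiplied by a fixed power of $x$. In the first case put $d_{i,r}=0$. Define
$$
\kappa_{i,r}=2j_it-t\sum_{l=r}^R(h_{l+1}-h_l)\min(d_{i,l}/2,m)\qquad(1\le r\le R+1).
$$
Let $\mu_r(x,l)$ be the last minimum of $\cL^*_Q\cap\cP_r$ for the norm $\max_ie^{\kappa_{i,l}}\sup_{I_l(x)}|p_i|$. Put $\mu_0=0$. Then $\mu(x)=\mu_R(x,R+1)$.

On all the intervals in question the variable is $\asymp U$. So the fixed powers of $x$ may be replaced by powers of $U$. Cover $[U,2U]$ by intervals of length $|I_r|$, and apply Lemma~\ref{coarse} on each of them. The suprema of a polynomial of bounded degree on overlapping intervals of equal length are comparable. Hence, for any fixed $\epsilon>0$,
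\begin{equation}\label{step1}
\int_U^{2U}\mu_r(x,r+1)^{1/m}dx\ll e^{\epsilon t}\int_U^{2U}\mu_r(x,r)^{1/m}dx .
\end{equation}

Next we estimate the quotient norm on $\cP_r/\cP_{r-1}\cong\cP^{(w_r)}$ that corresponds to $\mu_r(x_0,r)$. Write $w=w_r$, and let $j_i\ge|w|$. The monomial $x^{j_i-w}$ is the highest or the lowest one in the $i$th coordinate of $\cP_r$. So, modulo $\cP_{r-1}$, it equals a multiple of $x^e(x-x_0)^{d_{i,r}}$ for a suitable $e$. On $I_r(x_0)$ this multiple is $\ll U^{j_i-w}(|I_r|/U)^{d_{i,r}}$. The quotient norm is therefore $\ll\max_ie^{z_it}|c_i|$, where
$$
z_i=2j_i+(j_i-w)u-(h_r-1)d_{i,r}-\sum_{l=r}^R(h_{l+1}-h_l)\min(d_{i,l}/2,m).
$$

Compare this with Lemma~\ref{numeric} for the pair $(j_i/m,w/m)$, in which $h_0'=h_r$.
\begin{itemize}
\item For $h_l<h<h_{l+1}$, the weights $w_1,\dots,w_l$ are exactly those with $|2w'/m-u|<h$. So $d_{i,l}\ge mL(h)-2$. Replacing the sum by the integral costs at most $n+2$.
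\item If $h_r>1$, then $d_{i,r}\ge mL(h_0)-1$. For $u\le n$ this costs at most $h_r-1\le n+1$. For $u>n$ the weights are listed in decreasing order, so $d_{i,r}=j_i-w=mL(h_0)$ and there is no cost.
\end{itemize}
It follows that
$$
z_i\le\frac{j_i^2-w^2}m+\frac m2+2n+3 .
$$
Together with (\ref{graded}), this gives
\begin{equation}\label{step2}
\mu_r(x,r)\ll\mu_{r-1}(x,r)+\exp\bigl(((1/2+\varrho)m+2n+7/2)\,t\bigr).
\end{equation}
Apply (\ref{step1}) and (\ref{step2}) alternately for $r=R,\dots,1$, with $\epsilon=1/(2mR)$. In view of (\ref{m0}), we obtain (\ref{goal}).
\end{proof}

\heading{Completion of the proof of the main assertion.}

Let $D=\dim V$, and let $B$ be given by Lemma~\ref{contr} for $\epsilon=1/(4D)$. Alternative (b) of that lemma would take us out of the region $b\ge0$ when $b<B$. We first show how to exclude it there.

Consider the subspaces $V_0\ne0,V$ that are spanned by the eigenvectors of some $a$ as in (\ref{red}) with eigenvalue below some threshold. There are finitely many of them. Each is stable under the standard Borel subgroup of $G$, because every positive root takes a value at most $1$ at $a$. Since $V$ is irreducible, the stabiliser of $V_0$ is a proper parabolic subgroup. It therefore preserves a non-zero isotropic subspace of $\bbR^{2n}$.

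On the other hand, the non-zero $\SL_2(\bbR)$-invariant subspaces of $\bbR^n\oplus\bbR^n$ have the form $Y\oplus Y$, and none of them is isotropic. Hence no subspace $\delta_bg_0V_0$ with $g_0\in G$ is invariant under $\SL_2(\bbR)$. By compactness, we can choose $\eta$ in Lemma~\ref{contr} so small that alternative (b) fails for all decomposable vectors representing the subspaces
\begin{equation}\label{excl}
\delta_bg_0V_0,\qquad0\le b\le B,\quad g_0\in G_0 .
\end{equation}
Now fix $\tau\ge1$ as in Lemma~\ref{contr}, with $e^\tau$ an even integer. Then fix $K$ sufficiently large in terms of $\tau$ and $B$.

Let $b\ge0$ be an integer, and let $\cL=\delta_b\ga(t)\gu(x_0)\cL_Q$. By Lemma~\ref{unique},
\begin{equation}\label{sumk}
\E\cA(\ga(\tau)\gu(x)\cL)^{1/m}\le\sum_kK^{k/m}\,\E|\ga(\tau)\gu(x)\omega_k(\cL)|^{-1/km},
\end{equation}
where $k$ runs over the indices at which the maximum is attained for some $x$.

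Suppose $b<B$. Then the term $k=D$ is $O(1)$. If an index $k<D$ occurs, then by Lemma~\ref{unique} the ratio of the $(k+1)$st minimum of $\cL$ to the $k$th is as large as we please. Hence $\omega_k(\cL)$ represents the span of the first $k$ minima. By (\ref{red}) we have $\cL=\delta_bg_0aV_\bbZ$. The maps $(\delta_bg_0)^{\pm1}$ are bounded, and $V_\bbZ$ has a basis of eigenvectors of $a$. So this span is one of the subspaces (\ref{excl}), and $\omega_k(\cL)$ satisfies alternative (a).

Apply Lemma~\ref{contr} to the terms of (\ref{sumk}), and use $K^k|\delta_\beta\omega_k(\cL)|^{-1/k}\le\cA(\delta_\beta\cL)$. For every integer $b\ge0$ we obtain
\begin{equation}\label{rec}
\E\cA(\ga(\tau)\gu(x)\cL)^{1/m}\le\frac1{4(1+\tau)}\sum_{0\le\beta\le\tau}\cA(\delta_\beta\cL)^{1/m}
+\frac14\cA(\delta_{-B}\cL)^{1/m}+O(1),
\end{equation}
where the second term is absent if $b<B$.

In proving Theorem~\ref{th3} we may assume that $2U$ is an integer. For $t=\tau,2\tau,\dots$, let $\Phi(t,b)$ be the mean of $\cA(\delta_b\ga(t)\gu(x)\cL_Q)^{1/m}$ over $x\in[U,2U)\cap e^{-t}\bbZ$. It is comparable to the corresponding integral mean. Let $\Psi(t)$ be the maximum of $\Phi(t,b)$ over the integers $0\le b\le t$. Averaging (\ref{rec}) over $x_0$ gives
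$$
\Phi(t+\tau,b)\le\frac12\max_{0\le b'\le b+\tau}\Phi(t,b')+O(1),
$$
where $b'$ runs over integers. For $t<b'\le t+2\tau$, Lemma~\ref{boundary} gives $\Phi(t,b')\ll1$. Hence
$$
\Psi(t+\tau)\le\tfrac12\Psi(t)+O(1),
$$
uniformly in $t$ and $U$.

Finally, $h_Q^{-1}\gu(x)h_Q=\bigl(\begin{smallmatrix}1&xQ\\0&1\end{smallmatrix}\bigr)$, and $xQ$ may be reduced modulo integral symmetric matrices without changing the lattice. So the lattices $\gu(x)\cL_Q$, $x\in\bbR$, lie in a compact set, and $\Psi(\tau)\ll1$. By induction, $\Phi(t,0)\le\Psi(t)\ll1$ for all $t=\tau,2\tau,\dots$. A bounded change of $t$ changes $\alpha$ by a bounded factor. Therefore Lemma~\ref{theta} yields Theorem~\ref{th3}, and with it Theorems~\ref{th1} and~\ref{th2}. \hfill$\square$

\end{document}
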